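\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\SL}{SL}

\title{Gaussian fluctuations in the Duffin--Schaeffer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S(\alpha;H)$ count the reduced fractions $a/q$ with $q\le H$ and $|\alpha-a/q|<\psi(q)/q$. Central limit theorems for such counts go back to LeVeque, but they require $\psi$ to be regular. We prove that $S(\alpha;H)$ is asymptotically normal for every function $\psi(q)=O(1/q)$ whose Duffin--Schaeffer series diverges, with no assumption of monotonicity or of arithmetic structure. The proof uses the inverse theorem for the Gowers $U^3$ norm. We also prove a central limit theorem for functions $\psi$ of any size whose mass on each dyadic scale tends to zero, and we show that it is not enough for this mass to be uniformly small.
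\end{abstract}
\maketitle

\section{Introduction}

How many good rational approximations does a typical real number have? Fix a function $\psi:\N\to[0,1/2]$, and let
\[S(\alpha;H)=\#\Big\{(a,q)\in\Z\times\N:\ q\le H,\ (a,q)=1,\ \Big|\alpha-\frac aq\Big|<\frac{\psi(q)}q\Big\}.\]
When $\alpha$ is uniformly distributed in $[0,1]$, this random variable has mean
\[\Psi(H)=\sum_{q\le H}\frac{2\varphi(q)\psi(q)}{q}.\]
We write $V(H)$ for its variance. Duffin and Schaeffer \cite{DS} conjectured that if $\Psi(H)\to\infty$, then $S(\alpha;H)\to\infty$ for almost every $\alpha$. Erd\H os \cite{Er} proved this when $q\psi(q)$ takes a single nonzero value, Vaaler \cite{Va} when $\psi(q)=O(1/q)$, and Koukoulopoulos and Maynard \cite{KM} in general. Aistleitner, Borda and Hauke \cite{ABH} then showed that $S(\alpha;H)\sim\Psi(H)$ almost everywhere. Koukoulopoulos, Maynard and Yang obtained the error term $O(\Psi(H)^{1/2+\ep})$ by proving \cite[Theorem 2]{KMY} that
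\begin{equation}\label{eq:KMY}
V(H)\le\Psi(H)+O_\ep(\Psi(H)^{1+\ep})
\end{equation}
for every $\ep>0$, uniformly in $\psi:\N\to[0,1/2]$ and $H\ge1$.

Our subject is the distribution of the error $S(\alpha;H)-\Psi(H)$. LeVeque \cite{LV} began the study of its Gaussian behavior, for functions such that $q\psi(q)$ decreases slowly to zero. His work was continued by Philipp \cite{Ph} and Fuchs \cite{Fu}, and there are analogs in higher dimensions due to Dolgopyat, Fayad and Vinogradov \cite{DFV}, to Bj\"orklund and Gorodnik \cite{BG}, and to Bj\"orklund, Fregoli and Gorodnik \cite{BFG}. These results express the count as a sum along an orbit of the Gauss map or of a flow on a space of lattices. For this one needs $\psi$ to be regular. Whether the denominator of a convergent belongs to an arbitrary set of integers depends on all of the earlier partial quotients, and mixing gives no information about such an event. As far as we know, it has remained open whether the Gaussian law survives in the setting of Erd\H os and Vaaler. We show that it always does.

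\begin{theorem}\label{thm:EV}
Suppose that $\psi(q)\le C/q$ for all $q$, and that $\Psi(H)\to\infty$. Then $V(H)\asymp_C\Psi(H)$ for all large $H$, and
\[\frac{S(\alpha;H)-\Psi(H)}{\sqrt{V(H)}}\]
converges in distribution to the standard normal law.
\end{theorem}

For example, let $c>0$ and let $\mathcal A$ be any set of positive integers with $\sum_{q\in\mathcal A}\varphi(q)/q^2=\infty$. Then the number of reduced solutions of $|\alpha-a/q|<c/q^2$ with $q\in\mathcal A\cap[1,H]$ is asymptotically normal.

For larger functions $\psi$, we sort the denominators by the radius $\delta_q=\psi(q)/q$ of their intervals. For $j\ge1$, define the $j$th \emph{scale} and its \emph{mass} by
\[\cQ_j=\{q:2^{-j-1}<\delta_q\le2^{-j}\},\qquad \mu_j=\sum_{q\in\cQ_j}2\varphi(q)\delta_q.\]

\begin{theorem}\label{thm:slow}
Let $\psi:\N\to[0,1/2]$. Suppose that the masses $\mu_j$ are finite and tend to zero, and that $\Psi(H)\to\infty$. Then $V(H)\sim\Psi(H)$, and $(S(\alpha;H)-\Psi(H))/\sqrt{\Psi(H)}$ converges in distribution to the standard normal law.
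\end{theorem}

Suppose that $\psi$ is supported on $q_1<q_2<\cdots$. If $q_n$ is the largest member of $\cQ_j$, then $\mu_j\le2^{1-j}nq_n\le4n\psi(q_n)$. This gives the following corollary, which applies to primes, to polynomial values, and to every other sequence of denominators.

\begin{corollary}
If $\psi$ is supported on an increasing sequence $(q_n)$, with $\psi(q_n)=o(1/n)$ and $\Psi(H)\to\infty$, then the conclusions of Theorem \ref{thm:slow} hold.
\end{corollary}

No central limit theorem holds for all $\psi$. In fact, as a condition on the size of $\mu_j$, the hypothesis of Theorem \ref{thm:slow} cannot be replaced by any positive upper bound.

\begin{theorem}\label{thm:counter}
For every $\ep>0$ there is a function $\psi$ with $\mu_j\le\ep$ for all $j$ and $\Psi(H)\to\infty$, such that $(S(\alpha;H)-\Psi(H))/\sqrt{\Psi(H)}$ has a limiting distribution which is not normal.
\end{theorem}

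Section \ref{sec:slow} approximates $S$ by a martingale and proves Theorem \ref{thm:slow}. In the setting of Theorem \ref{thm:EV}, the quadratic variation of this martingale counts pairs of neighboring fractions with arbitrary weights on their denominators. Section \ref{sec:EV} shows, by quadratic Fourier analysis, that these pairs are equidistributed in very short intervals. Section \ref{sec:var} supplies the lower bound for the variance. Section \ref{sec:open} proves Theorem \ref{thm:counter} and lists some remaining questions.

\section{Slowly diverging series: Proof of Theorem \ref{thm:slow}}\label{sec:slow}

We replace $\psi$ by its restriction to $[1,H]$ and drop $H$ from the notation. This can only decrease the masses $\mu_j$. Let $E_q\subset\R/\Z$ be the union of the open intervals of radius $\delta_q$ about the reduced fractions with denominator $q$, and put
\[X_j=\sum_{q\in\cQ_j}1_{E_q},\qquad\text{so that}\qquad S=\sum_jX_j,\quad \E X_j=\mu_j.\]
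The following result is the basis for both of our limit theorems.

\begin{theorem}\label{thm:criterion}
Suppose that $\mu_j\le K$ for all $j$. For each $L\ge1$ there is a partition of $\N$ into consecutive intervals $I_0,I_1,\dots$, all of length $L$ except that $I_0$ may be shorter, with the following properties. Put
\[Y_b=\sum_{j\in I_b}X_j,\qquad m_b=\E Y_b,\qquad P=\sum_bY_b(Y_b-1).\]
Then $V\ll_K\Psi$ and
\begin{equation}\label{eq:Vblocks}
V=\sum_b\Var Y_b+O_K(\Psi L^{-1/2}).
\end{equation}
Moreover, let $\psi$ run through a sequence of such functions with $\Psi\to\infty$ and $V\gg\Psi$. If for each fixed $L$ we have
\begin{equation}\label{eq:hyp}
\E\max_bY_b^2=o(\Psi)\qquad\text{and}\qquad\E|P-\E P|=o(\Psi),
\end{equation}
then $(S-\Psi)/\sqrt V$ converges in distribution to the standard normal law.
\end{theorem}

We first deduce Theorem \ref{thm:slow}. Each $Y_b$ is the counting function of a restriction of $\psi$, so \eqref{eq:KMY} gives
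\begin{equation}\label{eq:pairs}
0\le\E Y_b(Y_b-1)=\Var Y_b+m_b^2-m_b\ll m_b^{3/2}+m_b^2.
\end{equation}
Fix $L$. Under the hypotheses of Theorem \ref{thm:slow}, the $m_b$ are bounded and tend to zero as $b\to\infty$, uniformly in $H$. Hence $\E P=o(\Psi)$ and $\sum_b\Var Y_b\sim\Psi$. As $L$ is arbitrary, \eqref{eq:Vblocks} shows that $V\sim\Psi$. Since $\max_bY_b^2\le1+2P$, both conditions in \eqref{eq:hyp} hold, and Theorem \ref{thm:slow} follows.

\subsection{Lemmas for the proof of Theorem \ref{thm:criterion}}

We need to know how differences of reduced fractions are distributed. The following formula underlies the overlap estimates of \cite{Er,Va,PV}. Given $q$ and $r$, let $\ell=[q,r]$. Let $n_1$ be the product of the primes which divide $q$ and $r$ to different powers, and let $n_2$ be the product of the other primes dividing $\ell$. By the Chinese Remainder Theorem, the number of pairs of reduced fractions modulo $1$ with $a/q-b/r\equiv k/\ell\pmod 1$ is $\varphi(q)\varphi(r)\mathfrak s(k)/\ell$, where
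\begin{equation}\label{eq:sk}
\mathfrak s(k)=1_{(k,n_1)=1}\frac{n_1}{\varphi(n_1)}\prod_{p\mid n_2}\frac{p(p-2+1_{p\mid k})}{(p-1)^2}.
\end{equation}

Write $e(x)=e^{2\pi ix}$, let $c_q(m)$ be the Ramanujan sum, and for a finite set $\cQ$ put $c_\cQ=\sum_{q\in\cQ}c_q$.

\begin{lemma}\label{lem:ram}
Let $\cQ\subset\N$ be finite, let $\Phi=\sum_{q\in\cQ}\varphi(q)$, and let $M\ge1$. Then
\[\sum_{0<|m|\le M}|c_\cQ(m)|^2\ll M\Phi+M^{1/4}\Phi^{7/4}.\]
\end{lemma}

\begin{proof}
Let $\delta=1/(4M)$, and let $Z(\alpha)$ count the reduced fractions within $\delta$ of $\alpha$ whose denominators lie in $\cQ$. Since $\widehat Z(m)=c_\cQ(m)\sin(2\pi m\delta)/(\pi m)$, the sum in the lemma is $\ll M^2\Var Z$. If all $q\in\cQ$ are at most $M$, then \eqref{eq:KMY} applies to $Z$ and gives the bound $O(M\Phi+M^{1/2}\Phi^{3/2})$.

In general, put $M'=\max(M,\sqrt{M\Phi})$. The bound just proved, with $M'$ in place of $M$, is acceptable for the members $q\le M'$ of $\cQ$. We may therefore keep only the members with $q>M'$.

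Take two of them, $q$ and $r$, and put $U=2\delta\ell$. Then $U\ge M'/(2M)$ and $n_1\le\ell^2/(qr)\le4U^2$. The product in \eqref{eq:sk} equals $\sum_{d\mid(k,n_2)}\lambda(d)$, where $0\le\lambda(d)\le d/\varphi(d)^2$ and $\sum_{d\mid n_2}\lambda(d)/d=1$. Thus for $0\le x\le U$,
\[\sum_{1\le k\le x}\mathfrak s(k)=\sum_{d\mid n_2,\ d\le x}\lambda(d)\Big(\frac xd+O\Big(\frac{2^{\omega(n_1)}n_1}{\varphi(n_1)}\Big)\Big)\le x+O(U^{1/2}).\]
The pairs of distinct fractions with denominators $q$ and $r$ therefore contribute
\[\frac{\varphi(q)\varphi(r)}{\ell^2}\sum_{0<|k|\le U}\mathfrak s(k)(U-|k|)\le4\delta^2\varphi(q)\varphi(r)\big(1+O(U^{-1/2})\big)\]
to $\E Z^2$. The pairs of equal fractions contribute $\E Z$ in total. Subtracting $(\E Z)^2$, we find that $M^2\Var Z\ll M\Phi+\Phi^2(M/M')^{1/2}$, which is acceptable.
\end{proof}

Let $\Pi_n$ denote conditional expectation with respect to the dyadic intervals of length $2^{-n}$, and let $\Delta_n=\Pi_n-\Pi_{n-1}$ for $n\ge1$. For $F\in L^2(\R/\Z)$, write
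\[\|F\|_{[M]}^2=\sum_{0<|m|\le M}|\widehat F(m)|^2.\]
If $M\ge2^n$, then
\begin{equation}\label{eq:dyadic}
\|\Pi_nF-\E F\|_2^2\ll\|F\|_{[M]}^2+\frac{2^n}M\|F\|_2^2.
\end{equation}
To see this, note that the mean of $e(m\alpha)$ over $[u2^{-n},(u+1)2^{-n})$ is $\theta_me(mu/2^n)$, with $|\theta_m|\le2^n/|m|$. The frequencies $|m|>M$ are then handled by orthogonality modulo $2^n$ and by Cauchy--Schwarz within each residue class.

\begin{lemma}\label{lem:decay}
If $\mu_j\le K$, then $\|\Delta_nX_j\|_2\ll_K2^{-|n-j|/16}\mu_j^{1/2}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Let $\Phi=\sum_{q\in\cQ_j}\varphi(q)\asymp2^j\mu_j$, and let $\cQ(s)=\{q\in\cQ_j:\delta_q>s\}$. Then
\[\widehat{X_j}(m)=\int_0^{2^{-j}}2\cos(2\pi ms)\,c_{\cQ(s)}(m)\,ds.\]
By Minkowski's inequality and Lemma \ref{lem:ram}, $\|X_j\|_{[M]}^2\ll(M/2^j)^{1/4}\mu_j$ for $M\le2^j$. Also $\|X_j\|_2^2\ll\mu_j$ by \eqref{eq:KMY}. For $n\le j$, the lemma follows from \eqref{eq:dyadic} with $M=2^{(n+j)/2}$.

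By the Fej\'er kernel and Lemma \ref{lem:ram}, the number of pairs of fractions in scale $j$ at distance at most $2^{2-j}$ is
\[\ll2^{-j}\sum_{|m|\le2^j}|c_{\cQ_j}(m)|^2\ll\Phi.\]
On a dyadic interval of length $2^{-n}$, the function $|X_j-\Pi_nX_j|$ is at most the number of endpoints $a/q\pm\delta_q$ in that interval. For $n\ge j$ it follows that $\|X_j-\Pi_nX_j\|_2^2\ll2^{-n}\Phi\ll2^{j-n}\mu_j$, which covers the remaining case.
\end{proof}

The operators $\Delta_n$ are mutually orthogonal projections. When the masses are bounded, Lemma \ref{lem:decay} therefore implies that
\begin{equation}\label{eq:cov}
|\Cov(X_i,X_j)|\ll2^{-|i-j|/32}(\mu_i\mu_j)^{1/2}.
\end{equation}
This holds equally well when $X_i$ and $X_j$ come from two different functions $\psi$. In particular,
\begin{equation}\label{eq:linear}
\Var\Big(\sum_jw_jX_j\Big)\ll\Psi\sup_j|w_j|^2.
\end{equation}

\subsection{Proof of Theorem \ref{thm:criterion}}

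The bound $V\ll\Psi$ is a case of \eqref{eq:linear}. For the rest we use a martingale approximation in the manner of Gordin \cite{Go}. For any of the $L$ possible partitions, set
\[D_b=\sum_{n\in I_b}\Delta_nS,\qquad B_b=Y_b-m_b.\]
The $D_b$ are martingale differences with $\sum_bD_b=S-\Psi$ and $\sum_b\E D_b^2=V$. The function $D_b-B_b$ is a signed sum of the terms $\Delta_nX_j$ for which exactly one of $n$ and $j$ lies in $I_b$. By Lemma \ref{lem:decay}, orthogonality in $n$, and Cauchy--Schwarz in $j$,
\[\sum_b\|D_b-B_b\|_2^2\ll\sum_{n,j\text{ in different intervals}}2^{-|n-j|/16}\mu_j.\]
At most $|n-j|$ of the partitions separate $n$ from $j$, so we can choose a partition for which this sum is $O(\Psi/L)$. Cauchy--Schwarz then gives
\begin{equation}\label{eq:DB}
\E\Big|\sum_bD_b^2-\sum_bB_b^2\Big|\ll\Psi L^{-1/2},
\end{equation}
and \eqref{eq:Vblocks} follows.

Now assume \eqref{eq:hyp}. We have $B_b^2=Y_b(Y_b-1)+(1-2m_b)Y_b+m_b^2$. By \eqref{eq:hyp} and \eqref{eq:linear}, for fixed $L$ the sum $\sum_bB_b^2$ is within $o(\Psi)$ of its mean in $L^1$. Let $L$ tend to infinity sufficiently slowly. Then \eqref{eq:DB} shows that $V^{-1}\sum_bD_b^2\to1$ in probability, while
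\[\E\max_bD_b^2\le2\E\max_bB_b^2+O(\Psi/L)=o(V).\]
By McLeish's theorem \cite[Theorem 2.3]{Mc}, the row sums of an array of martingale differences converge to the standard normal law if the largest term tends to zero in $L^2$ and the sum of the squares tends to $1$ in probability. Applying this to $D_b/\sqrt V$ completes the proof. \qed

\section{The range of Erd\H os and Vaaler: Proof of Theorem \ref{thm:EV}}\label{sec:EV}

In this section and the next, $\psi(q)\le C/q$ with $C\ge1$, and implied constants may depend on $C$. Every $q\in\cQ_j$ satisfies $q^2<2^{j+1}C$. Distinct fractions with denominators $q$ and $r$ are at least $1/(qr)$ apart, so
\begin{equation}\label{eq:bounded}
0\le X_j\le4C+1.
\end{equation}
In particular the masses are bounded, and the results of Section \ref{sec:slow} apply. However, $P$ is no longer negligible, and its effect on the variance could conceivably cancel the other terms. The next two propositions deal with these two difficulties.

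\begin{proposition}\label{prop:pairs}
Fix $L$. As $T\to\infty$, we have $\|X_jX_{j'}\|_{[2^j/T]}\to0$, uniformly in $\psi$ and in all $j,j'$ with $|j-j'|\le L$.
\end{proposition}

\begin{proposition}\label{prop:var}
If $\Psi$ is large enough in terms of $C$, then $V\gg\Psi$.
\end{proposition}

We begin by deducing Theorem \ref{thm:EV}. Given Proposition \ref{prop:var}, we need only check \eqref{eq:hyp}, and its first part follows from \eqref{eq:bounded}. Fix $L$ and put $P_b=Y_b(Y_b-1)$.

We claim that $\Cov(P_b,P_{b'})\to0$ uniformly as $b'-b\to\infty$. Choose $n$ halfway between $I_b$ and $I_{b'}$. Lemma \ref{lem:decay} and \eqref{eq:bounded} give $\|P_b-\Pi_nP_b\|_2\to0$. Proposition \ref{prop:pairs}, together with \eqref{eq:dyadic} and Lemma \ref{lem:decay}, gives $\|\Pi_nP_{b'}-\E P_{b'}\|_2\to0$. The claim follows.

Fix $\eta\in(0,1)$. There are at most $\Psi/\eta$ indices $b$ with $m_b>\eta$, so by the claim the sum of $P_b$ over these indices has variance $o(\Psi^2)$. By \eqref{eq:pairs}, the sum over the other indices has mean $O(\eta^{1/2}\Psi)$. As $\eta$ is arbitrary, this proves \eqref{eq:hyp}, and with it Theorem \ref{thm:EV}.

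We prove Proposition \ref{prop:pairs} in the remainder of this section.

\subsection{Reduction to a bilinear form}

Put $Q=2^{j/2}$. All denominators in the two scales are at most $AQ$, where $A=A(C,L)$. Fix $\ep>0$. Delete the denominators below $\ep Q$, and round each $Q^2\delta_q$ down to a multiple of $\ep$. By \eqref{eq:bounded}, this changes $X_jX_{j'}$ by $O_L(\ep^{1/2})$ in $L^2$. It therefore suffices to treat the modified product, and from now on implied constants may depend on $L$ and $\ep$.

Expand the product as a sum over pairs of fractions, and sort the terms by their radii. The pairs of equal fractions give $O(1)$ counting functions, each with a single radius $O(Q^{-2})$. By Lemma \ref{lem:ram}, each of these has $\|\cdot\|_{[Q^2/T]}^2\ll T^{-1/4}$. The other pairs give $O(1)$ functions of the form
\[W_{f,g}(\alpha)=\sum_{\substack{a_1/q_1\ne a_2/q_2\\ \ep Q\le q_1,q_2\le AQ}}f(q_1)g(q_2)\,1_{|\alpha-a_1/q_1|<\lambda_1/Q^2}\,1_{|\alpha-a_2/q_2|<\lambda_2/Q^2}.\]
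Here the fractions are reduced, $f$ and $g$ are bounded, and $\lambda_1,\lambda_2$ belong to a fixed finite set. We fix $\lambda_1$ and $\lambda_2$.

Suppose that the proposition fails. Then there is a sequence of data $(T,Q,f,g)$, with $T\to\infty$ and $Q^2\ge T$, along which $\|W_{f,g}\|_{[Q^2/T]}$ is bounded below. For each term choose a prime $N>AQ$ with $N\asymp Q$, and regard $f$ and $g$ as functions on $\Z/N\Z$.

As in \cite{Sz}, we take limits along a nonprincipal ultrafilter, written $\lim_Q$. The ultraproduct $G$ of the fields $\Z/N\Z$ is a field containing $\Q$, and it carries the Loeb probability measure. Uniformly bounded sequences of functions on $\Z/N\Z$ represent exactly the elements of $L^\infty(G)$. For two such sequences, define
\[\mathcal N(f,g)=\lim_{T\to\infty}\lim_Q\|W_{f,g}\|_{[Q^2/T]}.\]
The inner limit is nonincreasing in $T$. We obtain a contradiction if we show that $\mathcal N$ vanishes identically.

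Each $\alpha$ is covered by $O(1)$ pairs of fractions. Also, each $(q_1,q_2)$ arises from $O(1)$ pairs modulo $1$, because $q_1a_2-q_2a_1$ is bounded and nonzero. Hence
\[\mathcal N(f,g)\ll\|f\|_{L^2(G)}\|g\|_{L^2(G)}.\]
Since $\mathcal N$ is a seminorm in each variable, we may restrict $f$ and $g$ to any family of bounded functions whose span is dense in $L^2(G)$. We now construct such a family.

\subsection{Three kinds of weights}

A \emph{character} is a function $e_N(\xi n)=e(\xi n/N)$ with $\xi\in G$. By a \emph{Bohr set} we mean a sequence of sets
\[B=\{s\in\Z/N\Z:\|\xi_is/N\|<\rho\text{ for }1\le i\le d\},\]
with $d$ fixed and $\rho$ bounded away from zero. We use the following standard facts \cite[Chapter 4]{TV}. Every Bohr set has $|B|\gg N$. It contains a \emph{regular} Bohr set, whose size changes by a factor $1+O(d|\kappa|)$ when the radius is multiplied by $1+\kappa$, for small $\kappa$. Finally, by Bogolyubov's lemma, if $|U|\gg N$ then $2U-2U$ contains a Bohr set.

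A \emph{form} is a sequence of symmetric maps $\beta:B\times B\to\R/\Z$ on a Bohr set, additive in each variable whenever all the arguments lie in $B$. We call $\beta$ \emph{trivial} if $\|\beta\|\le1/10$ on some smaller Bohr set. In that case, dividing the radius by $n$ gives $\|\beta\|\le1/(10n)$, by additivity. Thus sums and differences of trivial forms are trivial. If $a\beta$ is trivial for some integer $a\ne0$, then so is $\beta$. Indeed, $\beta(as,at)=a^2\beta(s,t)$ for $s,t$ in a small Bohr set, and the dilate of a Bohr set by $a$ is a Bohr set. So the forms, taken modulo the trivial ones, make up a torsion-free abelian group.

For a function $h$ on $\Z/N\Z$, write
\[\square h(n;s,s',t,t')=h(n+s+t)\,\overline{h(n+s'+t)}\,\overline{h(n+s+t')}\,h(n+s'+t').\]

\begin{definition}\label{def:quad}
A sequence of functions $\chi$ with $|\chi|\in\{0,1\}$ is \emph{quadratic with form $\beta$} if for every $\eta>0$ there are a Bohr set $B$ and a set of at most $\eta N$ exceptional $n$ such that
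\[\square\chi(n;s,s',t,t')=|\chi(n)|\,e(\beta(s-s',t-t'))\]
for all other $n$ and all $s,s',t,t'\in B$.
\end{definition}

Characters are quadratic with form $0$. Products and conjugates of quadratic functions are quadratic.

\begin{lemma}\label{lem:dense}
The following functions together span a dense subspace of $L^2(G)$:
\begin{enumerate}
\item the characters;
\item the quadratic functions with nontrivial form;
\item the bounded functions $h$ with $\lim_Q\|h\|_{U^3}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closed spans of the characters and of the quadratic functions are $L^2(\mathcal Z_1)$ and $L^2(\mathcal Z_2)$ for certain $\sigma$-algebras $\mathcal Z_1$ and $\mathcal Z_2$. This is because both families contain $1$ and are closed under products and conjugation. In particular, the orthogonal projections onto these spaces preserve boundedness.

We use the inverse theorem of Green and Tao \cite[Theorem 2.7]{GT}. It says that if $h$ is bounded and $\|h\|_{U^3}\gg1$, then $|\sum_{n\in y+B_0}h(n)e(-\phi(n))|\gg N$ for some $y$, some regular Bohr set $B_0$, and some $\phi$ whose third differences vanish on every parallelepiped contained in $y+B_0$. The function $1_{y+B_0}e(\phi)$ is quadratic, with form
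\[\beta(s,t)=\phi(y+s+t)-\phi(y+s)-\phi(y+t)+\phi(y).\]
Indeed, for small $B$ the identity in Definition \ref{def:quad} holds whenever $n+2B$ is contained in $y+B_0$ or disjoint from it, and regularity bounds the number of other $n$. Therefore $f-\E(f|\mathcal Z_2)$ is of the third kind for every bounded $f$.

It remains to show that a quadratic function $\chi$ with trivial form lies in $L^2(\mathcal Z_1)$. Let $h=\chi-\E(\chi|\mathcal Z_1)$. Then $h$ is bounded and orthogonal to every character, so $\lim_Q\|h\|_{U^2}=0$. Given $\eta>0$, take $B$ so small that $\square\chi=|\chi(n)|+O(\eta)$ outside a set of $\eta N$ values of $n$. For each $n$, the average of $\square h$ over $s,s',t,t'\in B$ is nonnegative. It is also at most $(N/|B|)^4\|h\|_{U^2}^4$, as we see by extending first $t,t'$ and then $s,s'$ to the whole group. By Cauchy--Schwarz,
\[|\E_nh(n)\overline{\chi(n)}|^4\le\E_n\E_{s,s',t,t'\in B}\,\square h\cdot\overline{\square\chi}\le(N/|B|)^4\|h\|_{U^2}^4+O(\eta).\]
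Thus $\|h\|_2^2=\langle h,\chi\rangle=0$ in $L^2(G)$.
\end{proof}

From now on, $f$ and $g$ are each of one of these three kinds, and $|f|,|g|\le1$. Write $W=W_{f,g}$ and
\[W_T(\alpha)=\frac2T\int_0^{T/2}W(\alpha+s/Q^2)\,ds.\]
Comparing Fourier coefficients gives $\|W\|_{[Q^2/T]}^2\ll\Var W_T\le\|W_T\|_2^2$.

\subsection{The structured case: characters with rational frequencies}

Suppose that $f$ and $g$ are characters whose frequencies lie in $\Q\subset G$, with common denominator $D$. We have $e_N(u\overline Dq)=e(-u\overline Nq/D)e(uq/DN)$, where the bars denote inverses modulo $N$ and $D$. Along the ultrafilter, $N$ is constant modulo $D$ and $Q/N$ converges. So, with a uniform error $o(1)$, each of $f(q)$ and $g(q)$ is a fixed function of $q\bmod D$ times a fixed continuous function of $q/Q$. We ignore this error.

Let $\Gamma\subset\SL_2(\Z)$ be the subgroup of matrices whose first column is congruent to $(1,0)^{\mathsf T}$ modulo $D$. Put
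\[u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad d_Q=\begin{pmatrix}Q^{-1}&0\\0&Q\end{pmatrix}.\]
Since $(q,-a)u(\alpha)d_Q=(q/Q,Q(q\alpha-a))$, we can write $W(\alpha)=w(\Gamma u(\alpha)d_Q)$ for a fixed function $w$ on $\Gamma\backslash\SL_2(\R)$. This function is a sum over pairs of primitive vectors of a unimodular lattice lying in fixed bounded polygons. It is therefore bounded, and continuous almost everywhere.

We have $u(\alpha+s/Q^2)d_Q=u(\alpha)d_Qu(s)$, and the closed horocycles $\{\Gamma u(\alpha)d_Q:0\le\alpha\le1\}$ become equidistributed for Haar measure as $Q\to\infty$ (see \cite{Sa,EM}). Hence $\lim_Q\Var W_T$ is the Haar variance of $\frac2T\int_0^{T/2}w(\,\cdot\,u(s))\,ds$. This tends to zero as $T\to\infty$, because the horocycle flow is ergodic. Thus $\mathcal N(f,g)=0$.

\subsection{The remaining cases: sums over four fractions}

In every other case we will show that
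\begin{equation}\label{eq:goal}
\lim_Q\|W_T\|_2^2\ll_{f,g}T^{-1/2}
\end{equation}
for large $T$, which completes the proof of Proposition \ref{prop:pairs}.

Expand $\|W_T\|_2^2$ as a sum over quadruples of reduced fractions $z_i=a_i/q_i$, taken modulo simultaneous translation by integers. In these quadruples $q_i\asymp Q$, the distances $|z_1-z_2|$ and $|z_3-z_4|$ are nonzero and $O(Q^{-2})$, and
\[R:=Q^2|z_3-z_1|\ll T.\]
The summand is $f(q_1)g(q_2)\overline{f(q_3)g(q_4)}$ times a weight. The weight is $O(T^{-1}Q^{-2})$, and it equals $Q^{-2}$ times a continuous function of the quantities $Q^2(z_i-z_1)$.

For any fixed real $\tau$, the quadruples with
\begin{equation}\label{eq:exceptional}
R\le T^{1/2}\qquad\text{or}\qquad q_1/q_2=\tau+O(T^{-1/2})
\end{equation}
contribute $O(T^{-1/2})$ in absolute value, once $Q$ is large. Indeed, by the spacing of the fractions, each condition allows only $O(T^{1/2}Q^2)$ quadruples.

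Put $v_i=(q_i,a_i)$ and $d_{ik}=\det(v_i,v_k)=q_iq_k(z_k-z_i)$. The \emph{type} of a quadruple is the orbit of $(v_1,\dots,v_4)$ under right multiplication by $\SL_2(\Z)$. The type determines the $d_{ik}$, and for fixed $T$ there are finitely many types. If some $d_{ik}$ with $i\ne k$ vanishes, then $R\ll1$, and every quadruple of that type satisfies \eqref{eq:exceptional}. We discard these types.

Fix one of the other types, with representative $(\ell_1,\dots,\ell_4)$. Its quadruples are $(\ell_iM)_i$ with $M\in\SL_2(\Z)$. Modulo translation they are parametrized by the first column $x$ of $M$, and $q_i=\ell_i\cdot x$. The contribution of the type is therefore
\[\frac1{Q^2}\sum_{x\in\Z^2\text{ primitive}}\kappa(x/Q)F(x),\qquad F(x)=f(\ell_1\cdot x)g(\ell_2\cdot x)\overline{f(\ell_3\cdot x)g(\ell_4\cdot x)},\]
where $\kappa$ is a fixed Riemann integrable function of compact support.

Detect primitivity by $\sum_{d\mid x}\mu(d)$. The terms with $d>d_0$ contribute $O_T(1/d_0)$. For each remaining $d$, write $x=dy$ and approximate the periodization of $\kappa(dy/Q)$ modulo $N$, in mean, by a trigonometric polynomial in $y/N$ of bounded degree. We see that the contribution of the type tends to zero unless, for some $\rho\in\Q^2$,
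\begin{equation}\label{eq:Lambda}
\Lambda:=\lim_Q\E_{x\in(\Z/N\Z)^2}F(x)e_N(\rho\cdot x)\ne0.
\end{equation}
To prove \eqref{eq:goal}, it now suffices to find $\tau$, depending only on $f$ and $g$, such that \eqref{eq:exceptional} holds for every quadruple whose type satisfies \eqref{eq:Lambda}. We may assume that $R>T^{1/2}$, in which case
\begin{equation}\label{eq:ratios}
\frac{d_{13}}{d_{23}},\ \frac{d_{14}}{d_{24}}=\frac{q_1}{q_2}+O(R^{-1}),\qquad |d_{23}|\asymp R,\qquad d_{34}\ll1.
\end{equation}

Assume first that $f$ or $g$ is of the third kind in Lemma \ref{lem:dense}. The forms $\ell_i$ are pairwise independent, and the character $e_N(\rho\cdot x)$ can be absorbed into the first two factors of $F$ without changing their $U^3$ norms. Three applications of Cauchy--Schwarz bound the average in \eqref{eq:Lambda} by $\min(\|f\|_{U^3},\|g\|_{U^3})$. So no type satisfies \eqref{eq:Lambda}.

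Assume next that $f$ and $g$ are characters, with frequencies $\xi_1,\xi_2$ not both in $\Q$. Then \eqref{eq:Lambda} says that $\xi_1(\ell_1-\ell_3)+\xi_2(\ell_2-\ell_4)=-\rho$ in $G^2$. Fix a $\Q$-linear map $G\to\Q$ which vanishes on $\Q$ and sends $(\xi_1,\xi_2)$ to some $(u_1,u_2)\ne(0,0)$. Applying it gives $u_1(\ell_1-\ell_3)+u_2(\ell_2-\ell_4)=0$. Taking determinants with $\ell_3$, we get $u_1d_{13}+u_2d_{23}=u_2d_{43}$. By \eqref{eq:ratios}, $u_1q_1/q_2+u_2\ll R^{-1}$. For large $T$ this is impossible if $u_1=0$, and otherwise it gives \eqref{eq:exceptional} with $\tau=-u_2/u_1$.

Finally, assume that $f$ and $g$ are quadratic, with forms $\beta_1,\beta_2$ which are not both trivial. We claim that \eqref{eq:Lambda} forces the form
\[\beta=d_{13}d_{14}\beta_1+d_{23}d_{24}\beta_2\]
to be trivial. Choose $y,y'\in\Z^2$ with $\ell_i\cdot y=d_{i3}$ and $\ell_i\cdot y'=d_{i4}$ for all $i$. Replace $x$ by $x+sy+ty'$, and average over $s,t$ in a regular Bohr set $B$. The third factor of $F$ does not depend on $s$, and the fourth does not depend on $t$. Two applications of Cauchy--Schwarz remove these factors and the character, and leave
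\[|\Lambda|^4\le\lim_Q\E_x\E_{s,s',t,t'\in B}\prod_{i=1}^2\square f_i(\ell_i\cdot x;d_{i3}s,d_{i3}s',d_{i4}t,d_{i4}t'),\]
where $(f_1,f_2)=(f,g)$. If $B$ is small enough, Definition \ref{def:quad} now gives
\[\lim_Q\E_{t,t'\in B}\big|\E_{s\in B}e(\beta(s,t-t'))\big|^2\ge|\Lambda|^4/2.\]
So the set $U$ of $u\in B-B$ with $|\E_{s\in B}e(\beta(s,u))|\ge|\Lambda|^2/2$ has $\gg N$ elements. By regularity, there is a Bohr set $B'\subset B$ such that $|B\triangle(B+s_0)|\le|\Lambda|^2|B|/100$ for all $s_0\in B'$. Shifting $s$ by $s_0$ shows that $|e(\beta(s_0,u))-1|\le1/50$ for all $s_0\in B'$ and $u\in U$. Hence $\|\beta\|\le1/10$ on $B'\times(2U-2U)$, and the claim follows from Bogolyubov's lemma.

Forms modulo trivial forms make up a torsion-free group, and $\beta_1,\beta_2$ are not both trivial. The claim therefore leaves at most one possible value for $d_{13}d_{14}/(d_{23}d_{24})$, and this value depends only on $f$ and $g$. By \eqref{eq:ratios}, the ratio equals $(q_1/q_2)^2+O(R^{-1})$. Since $q_1/q_2\asymp1$, we again obtain \eqref{eq:exceptional}. This proves \eqref{eq:goal}, and hence Proposition \ref{prop:pairs}.

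\section{The size of the variance: Proof of Proposition \ref{prop:var}}\label{sec:var}

The variance could be small for two reasons. The intervals in a few isolated scales might nearly tile the circle, or the fluctuations in a long run of scales might cancel one another. We rule these out separately.

\begin{lemma}\label{lem:light}
There are $c_1>0$ and $j_1$, depending only on $C$, with the following property. If $Y$ is the sum of $X_j$ over a set of scales $j\ge j_1$, and $m=\E Y\le3/2$, then $\Var Y\ge c_1m$.
\end{lemma}

\begin{lemma}\label{lem:heavy}
If $n$ is large in terms of $C$ and $L$, and $\sum_{n<j\le n+L}\mu_j>3/2$, then
\[\sum_k2^{-|k-n|/16}\|\Delta_kS\|_2^2\gg_L1.\]
\end{lemma}

These lemmas imply Proposition \ref{prop:var}. Choose $L$ so large that the error term in \eqref{eq:Vblocks} is at most $c_1\Psi/4$. If the intervals $I_b$ with $m_b\le3/2$ carry at least half of the total mass, then Lemma \ref{lem:light} gives $V\ge c_1\Psi/4-O(1)$. Otherwise there are $\gg\Psi$ intervals with $m_b>3/2$, by \eqref{eq:bounded}. Summing Lemma \ref{lem:heavy} over all but $O(1)$ of them gives $V=\sum_k\|\Delta_kS\|_2^2\gg\Psi$.

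\subsection{Blocks of small mass: Proof of Lemma \ref{lem:light}}

We discard the scales which do not occur in $Y$. Let $A$ be large in terms of $C$, and then let $\ep$ be small and $j_1$ large in terms of $A$. Implied constants depend only on $C$.

Suppose that $\Var Y<\ep m$. As $Y$ takes integer values, $\Var Y\ge\{m\}(1-\{m\})$, and so $m=1+O(\ep)$. Thus
\begin{equation}\label{eq:tiling}
\|Y-1\|_1\ll\ep^{1/2},\qquad\sum_{q\ne r}|E_q\cap E_r|=\E Y(Y-1)\ll\ep.
\end{equation}
By \eqref{eq:cov} and \eqref{eq:tiling}, for every $t\ge1$ we have
\begin{equation}\label{eq:far}
\sum_{|i-j|>t}\mu_i\mu_j\ll\ep+2^{-t/32}.
\end{equation}
Since $\sum_{i,j}\mu_i\mu_j=m^2$, some scale has $\mu_j\gg1$. Put $Q=2^{j/2}$. Then $\cQ_j$ contains a set $\mathcal R$ of integers $q\asymp Q$ with $\sum_{q\in\mathcal R}\varphi(q)\gg Q^2$. In particular $|\mathcal R|\gg Q$.

We first show that the denominators $r>AQ$ have total mass $O(A^{-30})$. For $r>A^{480}Q$ this follows from \eqref{eq:far}, because $\delta_r\le C/r^2$. Call $r\in(AQ,A^{480}Q]$ \emph{good} if $(q,r)\le A^{1/2}$ for at least half of the $q\in\mathcal R$.

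In \eqref{eq:sk}, at least one of $\mathfrak s(1)$ and $\mathfrak s(2)$ is positive. So if $q\in\mathcal R$ and $(q,r)\le A^{1/2}$, there are reduced fractions $a/q$ and $b/r$ at distance at most $2/[q,r]\ll A^{-1/2}Q^{-2}$. The interval about $b/r$ then lies inside the interval about $a/q$, and $|E_q\cap E_r|\ge2\delta_r$. By \eqref{eq:tiling}, $\sum_{r\text{ good}}\delta_r\ll\ep/Q$. The good $r$ therefore have mass $O(A^{480}\ep)$.

If $r$ is not good, then
\[Q\log A\ll\sum_{q\in\mathcal R}\log(q,r)\ll Qh(r),\qquad\text{where }h(r)=\sum_{p\mid r}\frac{\log p}{p-1}.\]
For each fixed $\lambda>0$,
\[\sum_{r\le x}e^{\lambda h(r)}\le x\prod_p\Big(1+\frac{p^{\lambda/(p-1)}-1}p\Big)\ll_\lambda x.\]
Taking $\lambda$ large, we find that there are $O(xA^{-31})$ such $r\le x$. Each has mass at most $2C/r$, so together they have mass $O(A^{-30})$.

It follows that $Y'=\sum_{r\le AQ}1_{E_r}$ satisfies $\|Y'-1\|_1\ll A^{-30}$. Put $\theta=A^{-14}Q^{-2}$. Call a right endpoint of one of the intervals making up $Y'$ \emph{free} if no left endpoint lies within $\theta$ of it. For almost every $\alpha$, the difference $Y'(\alpha)-Y'(\alpha+\theta)$ is the number of right endpoints in $(\alpha,\alpha+\theta)$ minus the number of left endpoints there. So the number of free endpoints is at most $2\|Y'-1\|_1/\theta\ll A^{-16}Q^2$.

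Consequently, for $\gg Q^2$ fractions $a/q$ with $q\in\mathcal R$, there is a fraction $b/r$ with $r\le AQ$ such that
\begin{equation}\label{eq:abut}
\Big|\frac k{qr}-\delta_q-\delta_r\Big|\le\theta,\qquad\text{where }k=bq-ar\ge1.
\end{equation}
By spacing, each $b/r$ is paired with $O(1)$ fractions $a/q$. We may therefore discard the $O(Q^2/A^2)$ pairs with $r\le Q/A$. For the remaining pairs $k\ll A$, and each triple $(q,r,k)$ comes from at most $k$ of them. Thus for some $k$, the inequality \eqref{eq:abut} holds for $\gg Q^2/A^2$ pairs $(q,r)$.

Regard these pairs as the edges of a bipartite graph. By Cauchy--Schwarz there are $\gg Q^3/A^5$ triples $(q,q',r)$ in which $r$ is adjacent to both $q$ and $q'$. Hence some $q$ and $q'$ with $|q-q'|\gg Q/A^6$ have $\gg Q/A^5$ common neighbors. Two of these neighbors satisfy $|r-r'|\gg Q/A^5$. The alternating sum of the four instances of \eqref{eq:abut} eliminates the radii, and gives
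\[A^{-13}Q^{-2}\ll k\Big|\frac1q-\frac1{q'}\Big|\Big|\frac1r-\frac1{r'}\Big|\le4\theta.\]
This is false for large $A$, which proves the lemma. \qed

\subsection{Blocks of large mass: Proof of Lemma \ref{lem:heavy}}

Here constants may also depend on $L$. The idea is that a number very close to a fraction of small denominator has no other approximations in the scales $n<j\le n+L$, and that the other scales do not make up for this loss.

Let $Q=\lfloor2^{n/2}/(8\sqrt C)\rfloor$. If $r\in\cQ_j$, then $r\le(2^{j+1}C)^{1/2}$ and $\delta_r\le2^{-j}$. We can therefore fix $\eta\in(0,1/2)$, depending only on $C$ and $L$, such that
\begin{equation}\label{eq:cusp}
r(\eta/Q+2Q\delta_r)<1\qquad\text{for all }r\in\cQ_j\text{ with }n<j\le n+L.
\end{equation}
Define
\[\Theta(\alpha)=\#\{(a,q):Q<q\le2Q,\ |q\alpha-a|<\eta/Q\},\]
with no coprimality condition, so that $\E\Theta=2\eta$. Let $J>L$ be a large constant, and let $\Theta'\le\Theta$ count only the pairs with $(a,q)\le J^2$. Then $\E\Theta'=2\eta+O(J^{-2})$.

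Sorting by $(a,q)$ expresses $\Theta'$ as a sum of $J^2$ counting functions of reduced fractions. Each comes from a function bounded by $1/q$, and occupies $O(1)$ scales $n+O(1)$. By Lemma \ref{lem:decay} and \eqref{eq:cov},
\begin{equation}\label{eq:theta}
\|\Delta_k\Theta'\|_2\ll J^22^{-|k-n|/16},\qquad\sum_{|j-n|>J}|\Cov(X_j,\Theta')|\ll J^22^{-J/32}.
\end{equation}

Now let $r\in\cQ_j$ with $|j-n|\le J$, so that $r\ll_JQ$ and $\delta_r\ll_JQ^{-2}$. We have
\[\E(1_{E_r}\Theta)=\sum_{k\in\Z}\sum_{Q<q\le2Q}\nu(q,k)\,w_q(k/r).\]
Here $w_x(z)$ is the measure of $\{|y|<\delta_r:|z+xy|<\eta/Q\}$, and $\nu(q,k)$ is the number of reduced residues $b\bmod r$ with $qb\equiv k\pmod r$. Only $|k|\ll_J1$ can contribute.

The terms with $k=0$ are those in which $b/r$ is the reduced form of $a/q$. Summed over all $r$, they contribute at most $\E\Theta=2\eta$.

Suppose that $k\ne0$, and put $d=(k,r)$. Then $\nu(q,k)=\varphi(r)/\varphi(r/d)\le|k|$ if $(q,r)=d$, and $\nu(q,k)=0$ otherwise. An interval of length $x$ contains $x\varphi(r/d)/r+O(2^{\omega(r)})$ integers $q$ with $(q,r)=d$. As a function of $x\in[Q,2Q]$, the weight $w_x(z)$ has size and total variation $O(\delta_r)$. By partial summation,
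\[\sum_{Q<q\le2Q}\nu(q,k)w_q(k/r)=\frac{\varphi(r)}r\int_Q^{2Q}w_x(k/r)\,dx+O_J(Q^{1/2}\delta_r).\]
The function $w_x(z)$ is even and nonincreasing in $|z|$, so
\[\sum_{k\ne0}w_x(k/r)\le r\int_\R w_x(z)\,dz=\frac{4\eta r\delta_r}Q.\]
The terms with $k\ne0$ thus contribute at most $2\eta|E_r|+O_J(Q^{-3/2})$. When $n<j\le n+L$ they contribute nothing, by \eqref{eq:cusp}.

Summing over $r$ and using \eqref{eq:theta}, we obtain
\[\Cov(S,\Theta')\le2\eta-2\eta\sum_{n<j\le n+L}\mu_j+O(J^{-1}+J^22^{-J/32})+O_J(Q^{-1/2}).\]
This is at most $-\eta/2$ if first $J$ and then $n$ is large enough. On the other hand, $|\Cov(S,\Theta')|\le\sum_k\|\Delta_kS\|_2\|\Delta_k\Theta'\|_2$. The lemma follows from \eqref{eq:theta} and Cauchy--Schwarz. \qed

\section{A Counterexample and Further Questions}\label{sec:open}

The proof of Theorem \ref{thm:counter} adapts the example of Erd\H os and Fortet for lacunary series (see \cite{Ka}). Fix $0<\eta<1/4$. Choose integers $q_1\ge4$ and $q_{i+1}\ge4^{i+1}q_i$ such that $\varphi(q)/q\ge1-2^{-i}$ for both $q=q_i$ and $q=q_i+2$. This is possible because the mean of $\sum_{p\mid q(q+2)}1/p$ over $q\equiv-1\pmod{\prod_{p\le w}p}$ is $O(1/w)$. Let $\psi=\eta$ at all the integers $q_i$ and $q_i+2$, and let $\psi=0$ elsewhere. Then $\mu_j\le4\eta$ for all $j$.

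Put $F(x,\alpha)=1_{\|x\|<\eta}+1_{\|x+2\alpha\|<\eta}-4\eta$, and let $I$ be the number of $q_i\le H$. Then $\Psi(H)=4\eta I+O(1)$, and $S(\alpha;H)-\Psi(H)$ differs from $\sum_{i\le I}F(q_i\alpha,\alpha)$ by $O(1)$ in $L^1$. For fixed $\alpha$, the function $F(\cdot,\alpha)$ has mean zero and variance
\[v(\alpha)=4\eta-16\eta^2+2\max(0,2\eta-\|2\alpha\|).\]

Fix a real number $t$, and let $\gamma(\alpha)=\int_0^1e(tF(x,\alpha)/\sqrt I)\,dx$. This is an affine function of $v(\alpha)$ with slope $O(1/I)$, so the powers $\gamma^k$ with $k\le I$ have total variation $O(1)$. Working one period at a time, we see that $e(tF(q_i\alpha,\alpha)/\sqrt I)-\gamma(\alpha)$ has a primitive of size $O(q_i^{-1}I^{-1/2})$ on $[0,1]$. In the integral
\[\int_0^1\prod_{i\le I}e\big(tF(q_i\alpha,\alpha)/\sqrt I\big)\,d\alpha,\]
replace the factors by $\gamma(\alpha)$ one at a time, starting with $i=I$. At step $i$, the product of the other factors has total variation $O(q_{i-1})$, where $q_0=1$. Integration by parts bounds the total error by $O(I^{-1/2}\sum_iq_{i-1}/q_i)=o(1)$. So the integral tends to
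\[\int_0^1\exp(-2\pi^2t^2v(\alpha))\,d\alpha.\]
The limit law is thus a mixture of centered normal laws with variances $v(\alpha)$. Since $v$ is not constant, its fourth moment $3\int v^2$ exceeds $3(\int v)^2$, and it is not normal. Taking $4\eta\le\ep$ proves Theorem \ref{thm:counter}. \qed

\medskip

In this example $\psi$ does not tend to zero, and the same difference $2$ recurs between denominators in every scale. Many natural functions have bounded masses and no such obstruction, but are covered by neither Theorem \ref{thm:EV} nor Theorem \ref{thm:slow}.

\begin{question}
Let $\psi(n^3)=1/(2n)$, and let $\psi$ vanish off the cubes. Is $S(\alpha;H)$ asymptotically normal?
\end{question}

Our proof of Proposition \ref{prop:pairs} is by compactness, and gives no rate of convergence. For the same reason it does not determine the almost sure size of the error.

\begin{question}
In the setting of Theorem \ref{thm:EV}, is the distance to the normal law $O(\Psi(H)^{-c})$ for some $c>0$? Does $S(\alpha;H)$ satisfy the law of the iterated logarithm?
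\end{question}

\end{document}
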